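# Linear-Size Minors, Planar Emulators, and Light Subset Spanners via Highway Sharing in Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

A *$(1+\varepsilon)$-distance-approximating minor* of an edge-weighted graph with $k$ terminals is a reweighted minor that keeps all terminals and preserves their distances within a factor $1+\varepsilon$. For planar graphs, Cheung, Goranci, and Henzinger [ICALP'16] obtained such minors with about $k^2$ vertices. Chang, Krauthgamer, and Tan [STOC'22] reached near-linear size with planar emulators, which need not be minors. Chang and Conroy [FOCS'25] reached near-linear size with minors. These results leave open whether $O(k)$ vertices suffice for fixed $\varepsilon$, even for planar emulators.

We show that $O(k)$ vertices suffice in every proper minor-closed class. Our construction finds a *subgraph* that preserves terminal distances and has only $O(k)$ vertices of degree at least three. It has a step resembling the highway gluing that Chang, Conroy, Le, Solomon, and Than introduced for spanning tree covers of doubling graphs. It gives:

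1. A $(1+\varepsilon)$-distance-approximating minor with $O_h(k\,\varepsilon^{-5}\log^3(2/\varepsilon))$ vertices for every $K_h$-minor-free graph, with arbitrary edge weights.
2. A planar emulator of the same size for every planar graph, computed in linear time for fixed $\varepsilon$.
3. A subset spanner for minor-free graphs that has both constant lightness and $O(k)$ vertices of degree at least three.

## 1 Introduction

**Steiner point removal.** Let $G$ be an edge-weighted $n$-vertex graph with a set $K$ of $k$ *terminals*. When only terminal distances matter, one would like to replace $G$ by a graph whose size depends on $k$ alone. The complete graph on $K$ does this, but it loses structure such as planarity. A minor of $G$ retains that structure.

The *Steiner point removal* problem asks for a reweighted minor whose only vertices are the terminals. Constant distortion is possible for trees [Gup01] and for all minor-free graphs [CCL+24], but not for general graphs (see [CCCZ26]). Distortion close to $1$ is impossible even for a star whose leaves are the terminals.

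**Distance-approximating minors.** Better accuracy therefore requires some non-terminals. An *$\alpha$-distance-approximating minor* ($\alpha$-DAM) is a reweighted minor $M$ of $G$ that contains $K$ and satisfies
$$d_G(u,v)\le d_M(u,v)\le \alpha\, d_G(u,v)\qquad\text{for all }u,v\in K.$$
A *planar emulator* satisfies the same inequalities, but it only has to be planar. The table lists the main bounds known to us, where $\tilde O$ hides polylogarithmic factors.

| Input | Stretch | Output | Vertices | Reference |
|---|---|---|---|---|
| any graph | $1$ | minor | $O(k^4)$ | [KNZ14] |
| planar | $1$ | minor | $\Omega(k^2)$ | [KNZ14] |
| $K_h$-minor-free | $O_h(1)$ | minor | $k$ | [CCL+24] |
| planar | $1+\varepsilon$ | minor | $O((k\log k/\varepsilon)^2)$ | [CGH16] |
| planar | $1+\varepsilon$ | planar emulator | $k(\log k/\varepsilon)^{O(1)}$ | [CKT22] |
| $K_h$-minor-free | $1+\varepsilon$ | minor | $\tilde O_{h,\varepsilon}(k)$ | [CC25] |

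Linear size is thus known for large constant stretch and is impossible for stretch $1$. In between, the known constructions lose logarithmic factors.

> **Question 1.1.** Does every planar graph with $k$ terminals have a $(1+\varepsilon)$-DAM, or even a planar emulator, with $O_\varepsilon(k)$ vertices? Does every minor-free graph have such a DAM?

### 1.1 Main contribution

We answer both parts positively.

**Theorem 1.2.** *Fix $h$. For every $\varepsilon\in(0,1)$, every edge-weighted $K_h$-minor-free graph with $k$ terminals has a $(1+\varepsilon)$-DAM with $O_h(k\,\varepsilon^{-5}\log^3(2/\varepsilon))$ vertices and edges. It can be computed in polynomial time, and in time $n\cdot\varepsilon^{-O(1)}$ for planar graphs.*

The dependence on $k$ is optimal. A minor of a planar graph is planar, so the theorem also gives linear-size planar emulators.

**Subgraph sparsifiers.** We prove a stronger statement, in which edges may only be deleted. A *sparsifier* of $(G,K)$ is a subgraph $H$ containing $K$. It has *stretch* $\alpha$ if $d_H(u,v)\le\alpha\, d_G(u,v)$ for all $u,v\in K$. A *branch vertex* of $H$ is a vertex of degree at least three. The *size* of $H$ is the number of vertices that are terminals or branch vertices.

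**Theorem 1.3.** *Under the assumptions of Theorem 1.2, and within the same time bounds, one can compute a sparsifier of stretch $1+\varepsilon$ and size $O_h(k\,\varepsilon^{-5}\log^3(2/\varepsilon))$.*

Theorem 1.2 follows by suppressing the non-terminals of degree at most two (Observation 3.1), since $K_h$-minor-free graphs have linearly many edges.

**Light subset spanners.** As observed for tree covers in [CCLST25], a construction that only deletes edges inherits any weight bound on its input. This gives small size and small weight together.

**Corollary 1.4.** *Every connected $K_h$-minor-free graph with $k$ terminals has a sparsifier of stretch $1+\varepsilon$ and size $O_{h,\varepsilon}(k)$ whose weight is $O_{h,\varepsilon}(1)$ times that of a minimum Steiner tree of the terminals.*

*Proof.* There is a subgraph of stretch $1+\varepsilon/3$ on the terminals with the stated weight. This is due to Klein [Kle06] for planar graphs and to Cohen-Addad, Filtser, Klein, and Le [CFKL20] for minor-free graphs. Apply Theorem 1.3 to that subgraph with parameter $\varepsilon/3$. ∎

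**Dependence on $\varepsilon$.** We do not determine the best exponent of $1/\varepsilon$. A grid example, as in [KNZ14], shows that it is at least $1$ in Theorem 1.3.

**Observation 1.5.** *For $k\ge 4/\varepsilon$, there is a planar graph with at most $k$ terminals in which every sparsifier of stretch $1+\varepsilon$ has size $\Omega(k/\varepsilon)$.*

*Proof.* Let $m=\lfloor1/\varepsilon\rfloor$. Take the unit-weight $m\times m$ grid and attach a terminal by a unit edge to both ends of every row and column. Opposite terminals are at distance $m+1$. Every path between them other than the straight one has length at least $m+3>(1+\varepsilon)(m+1)$. All rows and columns must therefore be kept, giving $m^2$ branch vertices for $4m$ terminals. Take $\lfloor k/(4m)\rfloor$ disjoint copies. ∎

### 1.2 Organization

Section 2 outlines the construction and its relation to earlier work. Section 3 states two lemmas and derives Theorem 1.3 from them. Sections 4 and 5 prove the lemmas.

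## 2 Subgraph Sparsifier: An Overview

**Requests.** Shortest-path separators and portals [Tho04, AG06] reduce the $k^2$ terminal pairs to $N=O_h(k\log n/\varepsilon)$ pairs of vertices, which we call *requests*. It suffices to approximate the distance of each request. Overlaying their shortest paths creates $O(N^2)$ branch vertices, since any two paths may cross. This is essentially the construction of [CGH16].

**Highway sharing.** To save crossings we use a rerouting that resembles the gluing step of Chang, Conroy, Le, Solomon, and Than [CCLST25, Section 4]. They keep an exact shortest path, called a *highway*, through a collection of small clusters. When another shortest path runs into these clusters, they keep only its beginning and its end, and use the highway for the middle. Because the highway is exact, the detour costs only a constant number of cluster diameters, however many clusters lie in between.

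Their clusters come from a hierarchy of a doubling graph. Ours are short portions of the highways already built. We process requests from shortest to longest, so every existing cluster is small compared with the current request. This ordering makes the construction independent of the range of edge weights.

A request that meets many clusters tries to cover its middle with two existing highways. If it cannot, we add its whole path, and this links many pairs of clusters for the first time. Only so many pairs exist, which bounds the number of branch vertices by $O(N^{3/2}/\varepsilon)$. The counting is a path-buying argument of the kind used for additive spanners [BKMP10, Woo10].

**From subquadratic to linear.** Split the graph into pieces with about $r$ vertices and, on average, about $\sqrt r$ boundary vertices. Treating boundary vertices as terminals, the subquadratic bound shrinks a typical piece to about $r^{3/4}$ vertices. We then repeat.

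Repeatedly sparsifying such pieces is an idea from [CKT22]. If all rounds are allowed the same error, that error must shrink with the number of rounds, and logarithmic factors appear in the size. We instead tie the piece size and the error to the current ratio of vertices to terminals. While this ratio is large, we can use large pieces, and large pieces can be shrunk with very small error. The errors then form a geometric series, and the process continues until the ratio depends only on $h$ and $\varepsilon$.

## 3 Subgraph Sparsifier Algorithm

Graphs are simple and undirected, with positive edge weights. They may be disconnected, and pairs at infinite distance impose no condition. We assume $k\ge1$. Logarithms are natural, and from now on hidden constants may depend on $h$.

### 3.1 Reduced graphs and divisions

We say that $G$ *contains a subdivision of* a weighted graph $M$ if $V(M)\subseteq V(G)$ and each edge of $M$ is represented by a path in $G$ with the same ends and length. These paths must have disjoint interiors that avoid $V(M)$. This relation is transitive, and it implies that $M$ is a minor of $G$.

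**Observation 3.1.** *Given a sparsifier $H$ of size $s$, one can compute in linear time a graph $\operatorname{red}(H)$ on at most $s$ vertices, including $K$, with the same terminal distances as $H$. Moreover, $H$ contains a subdivision of $\operatorname{red}(H)$.*

*Proof.* Delete components without terminals, and repeatedly delete non-terminal leaves. Replace each maximal path or cycle whose interior consists of non-terminals of degree two by an edge of the same length. Finally, discard loops and keep only a lightest edge of each parallel class. Every remaining vertex is a terminal or a branch vertex of $H$, and no step changes a terminal distance. ∎

A *division* partitions the edges of a graph into subgraphs called *pieces*. A *boundary vertex* is a vertex lying in more than one piece. We use the following standard result.

**Theorem 3.2** ([Fre87, AST90, Goo95]). *For every $r\ge1$, every $n$-vertex $K_h$-minor-free graph has a division into pieces with $O(r)$ vertices each, such that the number of boundary vertices, summed over all pieces, is $O(n/\sqrt r)$. It can be computed in polynomial time, and in linear time for planar graphs.*

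### 3.2 Requests and highways

A *request* is a pair of distinct vertices in the same component. The first lemma is standard, and we prove it in Section 5.

**Lemma 3.3 (Request lemma).** *Let $G$ be a $K_h$-minor-free graph with $n$ vertices and $k$ terminals, and let $\delta\in(0,1)$. In polynomial time one can find $O(k\log(2n)/\delta)$ requests with the following property. Any two terminals $u,v$ in the same component are joined by a sequence $u=z_0,\dots,z_t=v$ in which consecutive vertices form requests and*
$$\sum_i d_G(z_i,z_{i+1})\le(1+\delta)\,d_G(u,v).$$

The second lemma, proved in Section 4, holds in every graph.

**Lemma 3.4 (Highway sharing lemma).** *Given a weighted graph $G$, a set of $N$ requests, and $\delta\in(0,1)$, one can find in polynomial time a subgraph $H$ such that:*

1. *$d_H(s,t)\le(1+8\delta)\,d_G(s,t)$ for every request $\{s,t\}$;*
2. *$H$ has at most $48N^{3/2}/\delta$ branch vertices.*

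**Corollary 3.5.** *For every $\delta\in(0,1)$, a $K_h$-minor-free graph with $n$ vertices and $k$ terminals has a sparsifier of stretch $1+\delta$ and size $O(k^{3/2}\log^{3/2}(2n)\,\delta^{-5/2})$. It can be computed in polynomial time.*

*Proof.* Apply both lemmas with parameter $\delta/20$, and add any missing terminals as isolated vertices. The stretch is at most $(1+\delta/20)(1+8\delta/20)\le1+\delta$. ∎

### 3.3 Constructing the sparsifier

Set
$$F=C\,\varepsilon^{-5}\log^3(2/\varepsilon),$$
where $C$ is a sufficiently large constant depending on $h$. The constant $a\ge1$ below comes from the running time in Lemma 3.6.

> **Halve$(G,K,g)$**, for an $n$-vertex graph $G$ and $F\le g\le n/k$:
> 1. Set $\delta=\varepsilon(F/g)^{1/10}$. Compute a division of $G$ with $r=g^2$.
> 2. For each piece $G_i$, let $K_i$ consist of its terminals and its boundary vertices.
> 3. If $K_i=\varnothing$, let $H_i$ be empty. Otherwise compute the sparsifier of $(G_i,K_i)$ of stretch $1+\delta$ from Corollary 3.5. Let $H_i$ be this sparsifier or $G_i$ itself, whichever has smaller size.
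> 4. Return $\operatorname{red}(H)$, where $H$ is the union of $K$ and all $H_i$.
>
> **Sparsify$(G,K)$**:
> 1. Set $M_0=G$, and write $n_j=|V(M_j)|$.
> 2. For $j=0,1,\dots$, as long as $n_j\ge Fk$, set
> $$g_j=\min\bigl\{\,n_j/k,\ F\,(n_0/n_j)^{1/(2a)}\bigr\},\qquad M_{j+1}=\text{Halve}(M_j,K,g_j).$$
> 3. Return the subdivision in $G$ of the last graph obtained.

**Lemma 3.6.** *Let $G$ be $K_h$-minor-free. The output of Halve$(G,K,g)$ has at most $n/2$ vertices, and it increases terminal distances by a factor of at most $1+\varepsilon(F/g)^{1/10}$. Apart from computing the division, the procedure takes $O(ng^a)$ time, for a constant $a\ge1$ depending only on $h$.*

*Proof.* *Stretch.* Split a shortest path between two terminals wherever consecutive edges belong to different pieces. Each resulting subpath lies in one piece $G_i$ and has both ends in $K_i$. So $H_i$ contains a replacement that is at most $1+\delta$ times as long.

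*Size.* Write $k_i=|K_i|$. A terminal that is not a boundary vertex lies in at most one piece. Theorem 3.2 and $k\le n/g$ therefore give
$$\sum_i k_i\le k+O(n/g)=O(n/g).$$
The size $s_i$ of $H_i$, with respect to $K_i$, satisfies two bounds:
$$s_i=O\bigl(k_i^{3/2}\log^{3/2}g\cdot\delta^{-5/2}\bigr)\qquad\text{and}\qquad s_i=O(g^2).$$
Raise the first to the power $2/3$ and the second to the power $1/3$, and multiply. This gives
$$s_i=O\bigl(k_i\,g^{2/3}\log g\cdot\delta^{-5/3}\bigr).$$

A branch vertex of $H$ is either a boundary vertex or a branch vertex of a single $H_i$. Hence the size $s$ of $H$ is at most $k+\sum_i s_i$. For a constant $C_1$ independent of $C$, we obtain
$$\frac sn\ \le\ C_1\,g^{-1/3}\log g\cdot\delta^{-5/3}\ =\ C_1\,\varepsilon^{-5/3}F^{-1/6}\cdot\frac{\log g}{g^{1/6}}.$$
The last fraction decreases for $g\ge e^6$, and $g\ge F\ge e^6$ when $C$ is large. Also $\log F\le\log C+8\log(2/\varepsilon)$ and $\log(2/\varepsilon)>1/2$. Thus
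$$\frac sn\ \le\ C_1\,\varepsilon^{-5/3}\,\frac{\log F}{F^{1/3}}\ \le\ \frac{C_1(2\log C+8)}{C^{1/3}}\ \le\ \frac12$$
for sufficiently large $C$. Observation 3.1 now bounds the number of output vertices.

*Time.* There are $O(n)$ pieces, each with $O(g^2)$ vertices, and $1/\delta\le g$. Each piece is therefore processed in time polynomial in $g$. ∎

*Proof of Theorem 1.3.* Every $M_j$ is a minor of $G$, so it is $K_h$-minor-free, and it is planar if $G$ is. In each round $F\le g_j\le n_j/k$, so Lemma 3.6 applies and $n_{j+1}\le n_j/2$.

Suppose there are $J$ rounds. Then $n_J<Fk$. By transitivity, $G$ contains a subdivision of $M_J$. This subdivision is a sparsifier of size less than $Fk$, with the same terminal distances as $M_J$.

For $0\le j<J$ we have $n_j\ge2^{J-1-j}Fk$ and $n_j\le2^{-j}n_0$. The error in round $j$ is therefore
$$\delta_j=\varepsilon\max\Bigl\{(Fk/n_j)^{1/10},\ (n_j/n_0)^{1/(20a)}\Bigr\}\le\varepsilon\Bigl(2^{-(J-1-j)/10}+2^{-j/(20a)}\Bigr).$$
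Both terms sum geometrically, so $\sum_j\delta_j=O(\varepsilon)$. The total stretch is at most $\prod_j(1+\delta_j)=1+O(\varepsilon)$. Dividing $\varepsilon$ by a constant at the start gives stretch $1+\varepsilon$.

Apart from the divisions, the total time is
$$O\Bigl(\sum_j n_jg_j^a\Bigr)=O\Bigl(F^a\sum_j\sqrt{n_0n_j}\Bigr)=O(F^an_0).$$
The divisions take polynomial time in general. For planar graphs they take $O(\sum_jn_j)=O(n_0)$ time. ∎

## 4 Highway Sharing

### 4.1 Highway construction

We first break ties between shortest paths. Number the edges of $G$, and give the $i$th edge the secondary weight $2^i$. Compare paths by length, and then by total secondary weight. Each connected pair now has a unique best path, which we call *canonical*. Subpaths of canonical paths are canonical. Consequently, **two canonical paths that meet intersect in a single subpath**, possibly a single vertex.

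The algorithm maintains a set of canonical paths called *highways*, whose union is $H$. It also maintains a partition of $V(H)$ into *clusters*. Both are initially empty, and a cluster never changes once it is created. A path *touches* a cluster if they share a vertex. Two distinct clusters are *linked* if some highway touches both.

Set $x=\lceil\sqrt N/\delta\rceil$. Process the requests in nondecreasing order of distance. For the current request $\{s,t\}$, let $P$ be the canonical path from $s$ to $t$. Let $\ell$ be its length, and let $m$ be the number of existing clusters that it touches.

**Step 1: add highways.**

- **Case A.** If $m\le4x$, add $P$ as a highway.

If $m>4x$, let $P_s$ be the shortest prefix of $P$ that touches $x$ clusters, and let $P_t$ be the shortest such suffix. Each touches exactly $x$ clusters, because clusters are disjoint.

A *middle cluster* is one that is touched by $P$ but by neither $P_s$ nor $P_t$. There are at least $m-2x>m/2$ middle clusters. In particular, $P_s$ and $P_t$ do not cover $P$, so they are vertex-disjoint. The vertices of $P$ in middle clusters lie between them.

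- **Case B.** If some middle cluster is linked both to a cluster touched by $P_s$ and to a cluster touched by $P_t$, add only $P_s$ and $P_t$ as highways.
- **Case C.** Otherwise, add $P$ as a highway.

**Step 2: create clusters.** For each highway $R$ just added and each integer $i\ge0$, consider the vertices $v$ of $R$ that were not previously in $H$ and satisfy
$$i\,\delta\ell\le d_G(s,v)<(i+1)\,\delta\ell.$$
If there are any, they form a new cluster.

The construction takes polynomial time.

### 4.2 Highway analysis: Proof of Lemma 3.4

**Observation 4.1.** *At most $4N/\delta$ clusters are created. When a request of length $\ell$ is processed, every existing cluster lies on a subpath of a single highway, and this subpath has length at most $\delta\ell$.*

*Proof.* A request adds at most two highways, each producing at most $1/\delta+1\le2/\delta$ clusters. A cluster created by a request of length $\ell'$ lies on a highway subpath of length at most $\delta\ell'$. The processing order gives $\ell'\le\ell$. ∎

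**Item 1: $H$ preserves the requests.** The following claim resembles the gluing estimate of [CCLST25].

**Claim 4.2.** *Suppose clusters $A$ and $B$ are linked when a request of length $\ell$ is processed. Then $d_H(u,v)\le d_G(u,v)+4\delta\ell$ for all $u\in A$ and $v\in B$.*

*Proof.* Some highway contains vertices $u'\in A$ and $v'\in B$. By Observation 4.1, both $d_H(u,u')$ and $d_H(v,v')$ are at most $\delta\ell$. The highway is a shortest path in $G$, so
$$d_H(u',v')=d_G(u',v')\le d_G(u,v)+2\delta\ell.$$
Adding the three bounds proves the claim. ∎

In Cases A and C, the distance of the request is preserved exactly. In Case B, the chosen clusters give vertices $u\in P_s$, $z\in P$, and $v\in P_t$, in this order along $P$. The cluster of $z$ is linked to the clusters of $u$ and $v$. Since $P_s$ and $P_t$ are added to $H$, two applications of Claim 4.2 give
$$d_H(s,t)\le d_G(s,u)+d_G(u,z)+d_G(z,v)+d_G(v,t)+8\delta\ell=(1+8\delta)\ell.$$
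Later requests only add edges, so this bound persists.

**Item 2: $H$ has few branch vertices.** We bound the new branch vertices by the number of touched clusters, and then sum over requests.

**Claim 4.3.** *Adding a highway $R$ that touches $q$ existing clusters creates at most $2q$ new branch vertices.*

*Proof.* A new branch vertex $v$ must already have belonged to $H$, and it must be incident to an edge of $R$ that was not in $H$. Let $A$ be its cluster. Fix an existing highway $Q_A$ that contains $A$.

The intersection $R\cap Q_A$ is a single subpath containing $v$. If $v$ were interior to this subpath, both edges of $R$ at $v$ would already belong to $H$. So $v$ is one of its two ends. Each touched cluster thus contains at most two new branch vertices. ∎

In Case B the two added highways are vertex-disjoint, so the claim applies to each separately. A request in Case A or B therefore creates at most $8x$ branch vertices. A request in Case C creates at most $2m$.

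**Claim 4.4.** *The sum of $m$ over all requests in Case C is at most $16N^2/(\delta^2x)$.*

*Proof.* Consider a request in Case C and one of its middle clusters $Z$. Since Case B does not apply, $Z$ is linked to none of the $x$ clusters touched by $P_s$, or to none of the $x$ clusters touched by $P_t$. Once $P$ is added, $Z$ is linked to all of them.

Thus each middle cluster belongs to at least $x$ newly linked pairs whose other member is not a middle cluster. Different middle clusters give different pairs. The request therefore links at least $xm/2$ pairs for the first time.

Linked pairs stay linked. By Observation 4.1, there are at most $\frac12(4N/\delta)^2$ pairs of clusters in total. Summing over the requests proves the claim. ∎

Since $\sqrt N/\delta\le x\le2\sqrt N/\delta$, the number of branch vertices is at most
$$8xN+\frac{32N^2}{\delta^2x}\le\frac{16N^{3/2}}{\delta}+\frac{32N^{3/2}}{\delta}=\frac{48N^{3/2}}{\delta}.$$
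This proves Lemma 3.4. ∎

## 5 Constructing a Small Request Set

This section follows the separator and portal method of [Tho04, AG06], which was applied to minors in [CGH16].

### 5.1 Separators and portals

**Theorem 5.1** (Abraham and Gavoille [AG06]). *For every $h$ there is a constant $p$ with the following property. In every connected weighted $n$-vertex $K_h$-minor-free graph, one can find in polynomial time collections of paths $\mathcal Q_1,\dots,\mathcal Q_b$, with at most $p$ paths in total, such that:*

1. *each path of $\mathcal Q_i$ is a shortest path in the* residual graph *obtained by deleting the vertices of $\mathcal Q_1,\dots,\mathcal Q_{i-1}$;*
2. *after all the paths are deleted, every component has at most $n/2$ vertices.*

For planar graphs, a single collection suffices [Tho04].

**Lemma 5.2** ([Tho04]). *Let $Q$ be a shortest path in a graph $G'$, and let $v$ be a vertex in the same component. One can find at most $1+4/\delta$ vertices of $Q$, called* portals, *such that every $q\in Q$ has a portal $y$ with*
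$$d_{G'}(v,y)+d_{G'}(y,q)\le(1+\delta)\,d_{G'}(v,q).$$

*Proof.* All distances in this proof are in $G'$. Start with a portal $y_0\in Q$ nearest to $v$, and put $\rho=d(v,y_0)$. Scan $Q$ from $y_0$ in each direction. Make $q$ a portal whenever the last portal $y$ in that direction fails the inequality for $q$.

The function $\varphi(q)=d(v,q)-d(y_0,q)$ takes values in $[-\rho,\rho]$. At each new portal,
$$\varphi(y)-\varphi(q)=d(v,y)+d(y,q)-d(v,q)>\delta\,d(v,q)\ge\delta\rho.$$
If $\rho=0$, this cannot happen. Otherwise it happens at most $2/\delta$ times in each direction. ∎

### 5.2 Choosing the requests: Proof of Lemma 3.3

Apply Theorem 5.1 to each component of $G$, and recurse on the components that remain. Consider each separator path $Q$, together with its residual graph $G'$.

1. For every terminal $v$ connected to $Q$ in $G'$, compute its portals on $Q$. Add a request between $v$ and each portal other than $v$.
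2. List all these portals in order along $Q$. Add a request between every two consecutive distinct portals.

A terminal takes part in $O(\log(2n))$ levels of the recursion. At each level it has $O(1/\delta)$ portals on each of at most $p$ paths. Step 2 adds at most one request per portal. The total number of requests is therefore $O(k\log(2n)/\delta)$.

Now let $P$ be a shortest path in $G$ between terminals $u$ and $v$. Every vertex is eventually deleted, so there is a first collection of separator paths that meets $P$. Let $Q$ be a path of this collection, and let $q\in P\cap Q$. The residual graph $G'$ of $Q$ contains all of $P$.

Let $y_u$ and $y_v$ be the portals of $u$ and $v$ that Lemma 5.2 provides for $q$. Follow requests from $u$ to $y_u$, through consecutive portals on $Q$ to $y_v$, and then to $v$, omitting repeated consecutive vertices. Distances in $G$ are no larger than distances in $G'$, so the total length of these requests is at most
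$$d_{G'}(u,y_u)+d_{G'}(y_u,q)+d_{G'}(q,y_v)+d_{G'}(y_v,v).$$
By Lemma 5.2, this is at most
$$(1+\delta)\bigl(d_{G'}(u,q)+d_{G'}(q,v)\bigr)=(1+\delta)\,d_G(u,v).$$
This proves Lemma 3.3 and completes the proofs of Theorems 1.2 and 1.3. ∎
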